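# A MUKAI INEQUALITY FOR POLARIZED VARIETIES AND ITS APPLICATIONS TO ADJUNCTION THEORY

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L)$ be a polarized variety of dimension $n$ with spectral value $\mu$. The divisor $K_X+\mu L$ cuts out a face of the cone of moving curves. Let $b$ be the dimension of this face. We prove that
$$b(\mu-1)\le n-\kappa(K_X+\mu L),$$
with no restriction on the singularities of $X$. When $X$ is smooth, we prove that $K_X+\mu L$ is nef as soon as $\mu>\frac{n+b}{b+1}$. Both bounds are sharp for every $b$. The first contains the generalized Mukai inequality for Fano manifolds. The second contains, for $b=1$, the conjecture of Beltrametti and Sommese on the spectral value. The main tool is a form of bend-and-break that keeps track of several divisors at once.

## 1. Introduction

Adjunction Theory studies a complex projective manifold $X$ with an ample divisor $L$ through the divisors $K_X+tL$. Suppose that $K_X$ is not pseudo-effective. As $t$ grows, $K_X+tL$ becomes pseudo-effective at the *spectral value* $\mu$, and nef at the *nef value* $\tau\ge\mu$. One says that $L$ is *$\mathbb Q$-normal* if $\mu=\tau$.

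The nef value is governed by extremal rays of $X$, and Mori Theory gives good control over it. The spectral value is harder to handle. It is reached only at the end of a Minimal Model Program, on a singular variety where the transform of $L$ need not be Cartier. For this reason the classification of smooth polytopes of small degree in [Mon13] assumes $\mathbb Q$-normality. In this paper we study the spectral value on $X$ itself, by means of the cone of moving curves $\overline{Mov}(X)$.

We allow $L$ to be any ample $\mathbb Q$-Cartier divisor such that
$$L\cdot C\ge1\quad\text{for every rational curve } C\subset X, \tag{1}$$
and we call such a pair $(X,L)$ a *polarized variety*. Condition (1) is automatic when $L$ is Cartier.

### 1.1 The spectral face

The *spectral face* of $(X,L)$ is
$$\mathcal F=\{\alpha\in\overline{Mov}(X)\mid (K_X+\mu L)\cdot\alpha=0\}.$$
We set $b=\dim\mathcal F$ and $\kappa=\kappa(K_X+\mu L)$. For singular $X$ these invariants are defined in Section 2.1. The numbers $\mu$ and $b$ are the invariants $a$ and $b$ of Batyrev and Manin [BM90]. They give the expected growth $B^{\mu}(\log B)^{b-1}$ of the number of rational points of height at most $B$ over a large number field.

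**Theorem 5.1.** *Let $(X,L)$ be a polarized variety of dimension $n$, with arbitrary singularities and $\mu>0$. Then*
$$b(\mu-1)\le n-\kappa .$$

For smooth $X$, the equality $b(\mu-1)=n$ characterizes $(\mathbb P^{\mu-1})^b$ (Theorem 5.3).

Let $X$ be a Fano manifold of pseudoindex $\iota$, and take $L=-K_X/\iota$. Then $\mu=\iota$ and $b=\rho(X)$, and the theorem reads $\rho(X)(\iota-1)\le n$. This is Mukai's conjecture [Muk88] in the generalized form of [BCDD03]. It was proved for toric varieties in [Cas06] and in dimension five in [ACO04]. To our knowledge, a proof for all Fano manifolds, by quantum cohomology, was announced by OpenAI in 2026; see [Li26] for related work. We claim no priority for the Fano case, and we do not use it. In Theorem 5.1 the Picard number of $X$ is arbitrary, and $K_X+\mu L$ may be negative on many curves.

### 1.2 $\mathbb Q$-normality

Beltrametti and Sommese conjectured that an ample line bundle on a manifold is $\mathbb Q$-normal if $\mu>\frac{n+1}{2}$ [BS95, 7.1.8]. For toric manifolds with $\mu>\frac{n+2}{2}$ this follows from [DDRP09] and [DN10]. We show that $\frac{n+1}2$ is the first term of a sequence of thresholds indexed by $b$.

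**Theorem 5.2.** *Let $(X,L)$ be a smooth polarized variety of dimension $n$. If*
$$\mu>\frac{n+b}{b+1},$$
*then $L$ is $\mathbb Q$-normal. Moreover, the nef value morphism is a Fano fibration of relative Picard number $b$ over a base of dimension less than $\mu$.*

Since $b\ge1$, the conjecture follows. For $b\ge2$ the theorem reaches spectral values of size about $n/(b+1)$, and Example 5.4 shows that no threshold in the sequence can be lowered.

### 1.3 Organization of the paper

Section 2 collects definitions and the results that we quote. Section 3 contains the main idea. We rescale the source of a rational curve, as in Mori's bend-and-break [Mor79], and record one function for each of $b$ chosen divisors. Making these functions vanish costs only $b$ parameters. It forces the curve to break off $b$ numerically independent components.

Section 4 produces the curves to be broken. The link between the spectral value and large families of curves was developed by Jovinelly, Lehmann and Riedl [JLR26]. Lemma 4.3 and the first step of Lemma 4.4 follow their construction of free curves in [JLR25]. Section 5 proves the main results, and Section 6 applies them to lattice polytopes.

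## 2. Preliminaries

We work over $\mathbb C$. The pullback of $L$ to a variety mapping to $X$ is again written $L$.

### 2.1 Spectral value and spectral face

Let $(X,L)$ be a polarized variety and $\pi:Y\to X$ a resolution. Set
$$\mu=\inf\{t\ge0\mid K_Y+tL\text{ is pseudo-effective}\},$$
and assume $\mu>0$. This number is rational [BCHM10], [HTT15]. The cone $\overline{Mov}(Y)$ is dual to the pseudo-effective cone [BDPP13]. Let $\mathcal F_Y$ be its face cut out by $K_Y+\mu L$. Define
$$V=\operatorname{Span}(\pi_*\mathcal F_Y)\subset N_1(X),\qquad b=\dim V,\qquad \kappa=\kappa(K_Y+\mu L).$$

If $Y_1\to Y$ is a higher resolution, then every exceptional divisor vanishes on $\mathcal F_{Y_1}$, and pushforward identifies $\mathcal F_{Y_1}$ with $\mathcal F_Y$. So the invariants do not depend on $Y$. For smooth $X$ they are those of the Introduction.

### 2.2 Rational curves

We count parameters with transcendence degrees. Let $k\subset\mathbb C$ be a countable algebraically closed field over which the varieties, maps and divisors under discussion are defined. For complex points $p,q$ of $k$-varieties, write $\operatorname{td}(p)$ for the transcendence degree of $k(p)$ over $k$, and $\operatorname{td}(p/q)$ for that of $k(p,q)$ over $k(q)$. A point $p$ of a $k$-variety is *generic* if $\operatorname{td}(p)$ equals the dimension of the variety.

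Let $F$ be smooth and projective of dimension $m$. A morphism $f:\mathbb P^1\to F$, possibly constant, is *free* if $f^*T_F$ is nef. Put $d(f)=\deg f^*T_F$. The following facts are in [Kol96, II.3].

* If the image of $f$ contains a generic point of $F$, then $f$ is free.
* If $f$ is free, then $\operatorname{Hom}(\mathbb P^1,F)$ is smooth of dimension $d(f)+m$ at $f$, and evaluation at any point of $\mathbb P^1$ is smooth at $f$.

In particular, a free $f$ satisfies
$$\operatorname{td}(f/f(0))\le d(f). \tag{2}$$

Now let $X$ be smooth and projective. A rational curve $\ell\subset X$ is *unsplit* if its class is not a sum of two or more classes of rational curves. The rational curves numerically equivalent to $\ell$ then form a proper family. For $Z\subset X$ closed, let $\operatorname{Loc}_\ell(Z)$ be the union of the members that meet $Z$. It is a closed set.

**Lemma 2.1** ([Occ06, Lemma 3.2], [ACO04, Lemma 5.1]). *Every curve in $\operatorname{Loc}_\ell(Z)$ is numerically equivalent to $\gamma+c\,\ell$, where $\gamma$ is an effective $\mathbb Q$-cycle on $Z$, possibly zero, and $c\in\mathbb Q$.*

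**Proposition 2.2** (Ionescu, Wiśniewski [Wis91]). *Let $R$ be a $K_X$-negative extremal ray with birational contraction. Every nontrivial fiber has dimension at least $\min\{-K_X\cdot C\mid C\text{ rational},\ [C]\in R\}$.*

**Theorem 2.3** ([Occ06]). *Suppose that $X$ has $b$ unsplit covering families of rational curves with linearly independent classes, of anticanonical degrees $n_1+1,\dots,n_b+1$, where $\sum n_i=\dim X$. Then $X\simeq\mathbb P^{n_1}\times\dots\times\mathbb P^{n_b}$.*

### 2.3 Foliations

For a foliation $\mathcal G$ we write $K_{\mathcal G}=-c_1(\mathcal G)$.

**Theorem 2.4** (Miyaoka, Bogomolov–McQuillan; see [KST07]). *Let $F'$ be a normal projective variety, $H$ an ample divisor, and $C$ a general complete intersection curve of sufficiently large multiples of $H$. Suppose $\deg T_{F'}|_C>0$. Then the positive part $\mathcal G$ of the Harder–Narasimhan filtration of $T_{F'}$ is a nonzero foliation with algebraic leaves. The bundle $\mathcal G|_C$ is ample, and $(T_{F'}/\mathcal G)|_C$ has degree at most $0$.*

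**Theorem 2.5** ([CP19, Section 3], [Dru17, Proposition 4.1]). *Let $\psi:\hat F\to S$ be a surjective morphism with connected fibers between smooth projective varieties, and let $\mathcal G$ be the foliation it induces. Let $(\hat F,\Delta)$ be klt, with $K_{\hat F}+\Delta$ $\mathbb Q$-effective on a general fiber. Then $K_{\mathcal G}+\Delta$ is pseudo-effective.*

## 3. Breaking Rational Curves

Throughout this section we work in the following setting.

> $(*)$ The pair $(X,L)$ is a polarized variety, $F$ is a smooth projective variety of dimension $m$, and $\pi:F\to X$ is a morphism that is birational onto its image. The number $\mu>1$ is rational, and $K_F+\mu L$ is pseudo-effective.

For a free $f:\mathbb P^1\to F$, let $[f]\in N_1(X)$ be the class of $\pi\circ f$. The *excess* of $f$ is
$$\varepsilon(f)=\deg f^*(K_F+\mu L)=\mu\,L\cdot[f]-d(f).$$
It is nonnegative, because the deformations of a free curve cover $F$. Its denominator is bounded independently of $f$.

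Fix an embedding $X\subset\mathbb P^N$ whose $0$-th coordinate does not vanish identically on $\pi(F)$. A nonzero tuple of polynomials $u\in\mathbb C[z]^{N+1}$ defines a morphism $\bar u:\mathbb P^1\to\mathbb P^N$ once its common factor is removed. The roots of that factor are the *base points* of $u$.

**Proposition 3.1.** *Let $D_1,\dots,D_b$ be Cartier divisors on $X$. Let $f$ be a free curve on $F$ that is a generic point of its component of $\operatorname{Hom}(\mathbb P^1,F)$, and suppose $D_i\cdot[f]>0$ for all $i$. Then there are a free curve $f_0$ on $F$ and effective $1$-cycles $T,T'$ on $X$ with rational components, with the following properties, where $y=f(0)$ and $w=f_0(0)$.*

*(a) $[f]=[f_0]+[T]+[T']$.*

*(b) $T$ is connected and contains $\pi(y)$ and $\pi(w)$. Some effective cycle $\gamma$ supported on $T$ satisfies $D_i\cdot\gamma>0$ for all $i$.*

*(c) $\operatorname{td}(w/y)\ge d(f)-d(f_0)-b-L\cdot T'$.*

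*Proof.* **Step 1: the family.** Put $x=f(\infty)$. Both $x$ and $y$ are generic points of $F$. Inside the component of $f$, consider the maps $g$ with $g(0)=y$ and $g(\infty)=x$. Let $M$ be an irreducible component of this set containing $f$. It is defined over the algebraic closure $k'$ of $k(x,y)$, and
$$\dim M=d(f)+m-\operatorname{td}(x,y).$$
The connected group $\mathbb C^*$ acts on $M$ by $g_t(z)=g(z/t)$.

Let $\delta$ be the degree of $\pi\circ f$ in $\mathbb P^N$. For $g\in M$, the map $\pi\circ g$ is given by a unique tuple $u^g$ of polynomials of degree at most $\delta$ whose $0$-th entry is monic of degree $\delta$. The morphism $g\mapsto u^g$ is injective.

Write $D_i\sim A_i-A_i'$, where $A_i,A_i'$ are effective Cartier divisors, defined over $k$ and not containing $\pi(F)$. They avoid $\pi(x)$ and $\pi(y)$. For each of these divisors $A$, let $p^g_A(z)$ be the monic polynomial whose divisor of zeros is $(\pi\circ g)^*A$. Define invertible regular functions on $M$ by
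$$\theta_i(g)=p^g_{A_i}(0)/p^g_{A_i'}(0),\qquad i=1,\dots,b.$$
Let $\overline M$ be the closure of the image of
$$M\longrightarrow \mathbb C[z]_{\le\delta}^{N+1}\times\mathbb C^b,\qquad g\longmapsto\big(u^g,\theta_1(g),\dots,\theta_b(g)\big).$$

**Step 2: the degeneration.** We have
$$u^{g_t}(z)=t^\delta u^g(z/t),\qquad \theta_i(g_t)=t^{D_i\cdot[f]}\,\theta_i(g).$$
As $t\to0$, the first expression converges and the second tends to $0$. Hence $\overline M\cap\{\theta_1=\dots=\theta_b=0\}$ is nonempty, and so it has codimension at most $b$ in $\overline M$. Choose a point $(u,0)$ that is generic over $k'$ in one of its components. Then
$$\operatorname{td}(x,y,u)\ge d(f)+m-b. \tag{3}$$

The map $\bar u$ has image in $\pi(F)$ and sends $\infty$ to $\pi(x)$. It lifts to $f_0:\mathbb P^1\to F$ with $f_0(\infty)=x$. Since $x$ is generic, $f_0$ is free.

Choose a smooth pointed curve $(B,o)$ and a morphism $B\setminus\{o\}\to M$ whose limit in $\overline M$ is $(u,0)$. It defines a rational map $B\times\mathbb P^1\dashrightarrow X$. The points of indeterminacy are exactly the points $(o,a)$ with $a$ a base point of $u$. Resolve them by point blowups $\eta:S\to B\times\mathbb P^1$, and let $\Phi:S\to X$ be the resulting morphism.

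Let $T$ be the pushforward by $\Phi$ of the part of the fiber $S_o$ lying over $(o,0)$. Let $T'$ be the pushforward of the remaining $\eta$-exceptional part of $S_o$. Then (a) holds. Each nonzero base point contributes a rational curve to $T'$. By (1), $u$ has at most $L\cdot T'$ distinct nonzero base points.

**Step 3: proof of (b).** Write
$$\eta^*(B\times\{0\})=\Gamma+\sum m_jE_j,$$
where $\Gamma$ is the strict transform and the curves $E_j$ lie over $(o,0)$. Put $\gamma=\sum m_j\Phi_*E_j$. This is an effective cycle supported on $T$.

Let $A$ be one of the $A_i,A_i'$. The divisor $\eta_*\Phi^*A$ misses $B\times\{\infty\}$, so it is defined by a monic polynomial $p_A$ with coefficients regular on $B$. Away from $o$ this is the polynomial of Step 1. The order of $p_A(0)$ at $o$ is the local intersection number of $\eta_*\Phi^*A$ and $B\times\{0\}$ at $(o,0)$.

Since $\Phi(\Gamma)=\pi(y)\notin A$, the divisor $\Phi^*A$ misses $\Gamma$. The projection formula then gives
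$$\operatorname{ord}_o p_A(0)=\Phi^*A\cdot\sum m_jE_j=A\cdot\gamma .$$
Therefore $D_i\cdot\gamma=\operatorname{ord}_o\theta_i>0$ for all $i$.

In particular $T\ne0$. Its support is the image of the connected curve $\eta^{-1}(o,0)$. That curve meets both $\Gamma$ and the strict transform of $\{o\}\times\mathbb P^1$, so $T$ contains $\pi(y)$ and $\pi(w)$.

**Step 4: proof of (c).** The point $x$ and the tuple $u$ are algebraic over the field generated by $f_0$ and the nonzero base points. Using (2), we get
$$\operatorname{td}(x,y,u)\le\operatorname{td}(y,f_0)+L\cdot T'\le m+\operatorname{td}(w/y)+d(f_0)+L\cdot T'.$$
Comparing with (3) gives (c). $\square$

**Definition 3.2.** A class $\alpha\in N_1(X)$ is a *spectral limit on $F$* if there are free curves $f_j$ on $F$ and numbers $q_j\to\infty$ such that $[f_j]/q_j\to\alpha$ and the excesses $\varepsilon(f_j)$ are bounded.

A subset of a vector space is *thick* if it is not contained in a finite union of proper subspaces.

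**Theorem 3.3.** *In the setting $(*)$, let $V\subset N_1(X)$ be a subspace of dimension $b\geq 1$ in which the spectral limits on $F$ form a thick subset. Let $\lambda:N_1(X)\to\mathbb R^b$ be a rational linear map that is bijective on $V$. Then there are a generic point $y\in F$, a point $w\in F$, and a connected effective $1$-cycle $T$ with rational components through $\pi(y)$ and $\pi(w)$, such that:*

*(i) the images under $\lambda$ of the components of $T$ span $\mathbb R^b$;*

*(ii) $\operatorname{td}(w/y)\ge\mu\,L\cdot T-b$.*

*Proof.* Curves of $L$-degree at most $(m+b)/\mu$ have finitely many numerical classes. Subsets of their images under $\lambda$ span finitely many proper subspaces of $\mathbb R^b$. Let $\mathcal W$ be the union of these subspaces, including $\{0\}$.

Choose a spectral limit $\alpha\in V$ with $\lambda(\alpha)\notin\mathcal W$. Choose an open rational simplicial cone $\sigma\subset\mathbb R^b$ containing $\lambda(\alpha)$ and disjoint from $\mathcal W$. There are Cartier divisors $D_1,\dots,D_b$ with
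$$\lambda^{-1}(\sigma)=\{\gamma\mid D_i\cdot\gamma>0\text{ for all }i\}.$$

Let $f_j$ be curves approximating $\alpha$, with $\varepsilon(f_j)\le c$. Take $j\gg0$, and apply Proposition 3.1 to a generic deformation $f$ of $f_j$. By (a) and the definition of excess, (c) becomes
$$m\ \ge\ \operatorname{td}(w/y)\ \ge\ \mu\,L\cdot T+(\mu-1)L\cdot T'-b+\varepsilon(f_0)-\varepsilon(f). \tag{4}$$
If $\varepsilon(f_0)<\varepsilon(f)$, replace $f$ by a generic deformation of $f_0$ and repeat.

The excess is nonnegative with bounded denominator, so the number of replacements is bounded independently of $j$. By (4), each replacement subtracts from $[f]$ an effective class of $L$-degree at most $(m+b+c)/(\mu-1)$. Since $D_i\cdot[f_j]\to\infty$, the hypothesis $D_i\cdot[f]>0$ persists throughout when $j$ is large.

We thus reach a step with $\varepsilon(f_0)\ge\varepsilon(f)$. There (4) gives (ii), and also $L\cdot T\le(m+b)/\mu$. By (b), the span of the images of the components of $T$ meets $\sigma$. So it is not contained in $\mathcal W$, and must be all of $\mathbb R^b$. $\square$

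## 4. Rational Curves Near the Spectral Face

In this section $(X,L)$ is a polarized variety of dimension $n$ with $\mu>1$. The invariants $V,b,\kappa$ are those of Section 2.1.

**Proposition 4.1.** *The subspace $V$ is rational, and the following hold.*

*(i) There is a morphism $F\to X$ as in $(*)$, with $\dim F=n-\kappa$, such that the spectral limits on $F$ that lie in $V$ form a thick subset of $V$.*

*(ii) If $X$ is smooth, then the spectral limits on $X$ that lie in $V$ also form a thick subset of $V$.*

We first fix a model. On a resolution of $X$, choose a klt boundary $\Delta\sim_{\mathbb Q}\mu L$. Since $\Delta$ is big, [BCHM10] provides a $\mathbb Q$-factorial minimal model $(Y',\Delta')$ and a fibration $h:Y'\to Z$ such that
$$K_{Y'}+\Delta'\sim_{\mathbb Q}h^*H_Z,$$
where $H_Z$ is ample and $\dim Z=\kappa<n$. Choose a higher resolution $\pi:Y\to X$ on which $\phi:Y\to Y'$ is a morphism. Then
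$$K_Y+\mu L\sim_{\mathbb Q}\phi^*h^*H_Z+E, \tag{5}$$
where $E\ge0$ and its components are exactly the $\phi$-exceptional divisors.

Let $F'$ be a general fiber of $h$, let $F=\phi^{-1}(F')$, and put $m=n-\kappa$. The variety $F$ is smooth with trivial normal bundle, and $K_F+\mu L\sim_{\mathbb Q}E|_F$. Hence $\pi|_F$ satisfies $(*)$.

For an ample divisor $H$ on $Y'$, put
$$\alpha_H=(\phi^*H)^{m-1}\cdot F\in N_1(Y).$$
Let $C_H\subset F'$ be a general complete intersection of $m-1$ large multiples of $H$, with $C_H=F'$ if $m=1$. It avoids any given closed subset of codimension two in $F'$, so we may regard it as a curve in $F$ disjoint from $E$. Its class is a positive multiple of $\alpha_H$. It moves in a family covering $Y$, so $\alpha_H\in\mathcal F_Y$.

The next lemma is a form of the usual description of the invariant $b$; compare [HTT15] and [LTT18].

**Lemma 4.2.** *The classes $\pi_*\alpha_H$ form a thick subset of $V$.*

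*Proof.* We first show that the $\alpha_H$ span $\operatorname{Span}\mathcal F_Y$. Let $D$ be a divisor on $Y$ that vanishes on all $\alpha_H$, and put $D'=\phi_*D$. Then $D'\cdot H^{m-1}\cdot F'=0$ identically in $H$. If $m\ge2$, differentiating in the direction $D'$ gives $D'^2\cdot H^{m-2}\cdot F'=0$. So $D'|_{F'}\equiv0$, by the Hodge index theorem. This is also clear when $m=1$.

The pair $(F',\Delta'|_{F'})$ is klt, with big boundary and trivial log canonical class. Hence $H^1(F',\mathcal O_{F'})=0$ by Kawamata–Viehweg vanishing. It follows that $D'$ is torsion on the generic fiber of $h$. Thus $D$ is $\mathbb Q$-linearly equivalent to a combination of components of $E$ and prime divisors that do not dominate $Z$.

By (5), each of these prime divisors occurs in an effective divisor $\mathbb Q$-linearly equivalent to $K_Y+\mu L$. So each of them vanishes on $\mathcal F_Y$, and hence $D$ does too. This proves the spanning claim.

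Finally, $H\mapsto\pi_*\alpha_H$ is a polynomial map, and ample classes are Zariski dense in $N^1(Y')$. If its values lay in a finite union of proper subspaces of $V$, they would all lie in one of them. $\square$

**Lemma 4.3.** *The bundle $T_F|_{C_H}$ is ample.*

*Proof.* Write $C=C_H$. We have $-K_F\cdot C=\mu L\cdot C>0$, which settles the case $m=1$. For $m\ge2$, let $\mathcal G\subset T_{F'}$ be the foliation of Theorem 2.4. It satisfies $K_{\mathcal G}\cdot C\le K_F\cdot C$.

Suppose $\mathcal G\ne T_{F'}$. Choose a smooth birational model $\hat F\to F$ on which $\mathcal G$ is induced by a fibration $\psi:\hat F\to S$, with $S$ smooth and $\dim S>0$. Being general, $C$ lies in the open set over which $\hat F\to F'$ is an isomorphism. Let $A$ be very ample on $S$. A general member of $|\psi^*A|$ has nonzero pushforward on $F'$, so $\psi^*A\cdot C>0$.

The divisor $L$ is nef and big on $\hat F$. So for small rational $\epsilon>0$ there is a klt boundary $\hat\Delta\sim_{\mathbb Q}\mu L-\epsilon\psi^*A$. The divisor $K_{\hat F}+\hat\Delta$ is $\mathbb Q$-effective on a general fiber of $\psi$. Since $C$ is movable, Theorem 2.5 gives
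$$0\le(K_{\mathcal G}+\hat\Delta)\cdot C\le(K_F+\mu L)\cdot C-\epsilon\,\psi^*A\cdot C<0.$$
This contradiction shows that $\mathcal G=T_{F'}$. $\square$

**Lemma 4.4.** *In the setting $(*)$, let $C\subset F$ be a smooth curve with $T_F|_C$ ample and $(K_F+\mu L)\cdot C=0$. Then $\alpha=\pi_*[C]$ is a spectral limit on $F$.*

*Proof.* Let $g$ be the genus of $C$, and fix a point $p\in C$.

**Step 1: maps of large degree from $C$.** Spread out $C\subset F$, the point $p$, and generators of the Néron–Severi group of $F$ over a finitely generated subring of $\mathbb C$. Reduce at a general closed point. The restricted tangent bundle stays ample. By [Har66, Proposition 7.3], its high Frobenius pullbacks are globally generated after any fixed twist.

Compose the inclusion of the reduced curve with a high power of its Frobenius endomorphism over the finite residue field. We obtain maps $f$ of class $q[C]$, with $q$ arbitrarily large, such that $H^1(f^*T_F(-p))=0$. The relative Hom scheme is smooth over the base at such a point. So there are complex maps $f:C\to F$ with the same class and the same vanishing.

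Evaluation at $p$ is smooth at $f$. After deforming $f$, we may assume that $x=f(p)$ is generic. The deformations of $f$ sending $p$ to $x$ form a variety of dimension
$$\chi(f^*T_F(-p))=q\mu\,L\cdot\alpha-mg.$$
Fixing the isomorphism class of $\mathcal A=(\pi\circ f)^*\mathcal O(1)$ imposes at most $g$ conditions. This leaves an irreducible family $M$ with
$$\dim M\ge q\mu\,L\cdot\alpha-(m+1)g. \tag{6}$$

**Step 2: passing to genus zero.** Choose a local coordinate $z$ at $p$ and a local trivialization of $\mathcal A$. Choose a basis $(e_j)_{j\in J}$ of $H^0(C,\mathcal A)$ with $e_j=z^j+O(z^{j+1})$; here $0\in J$. Let $\hat x\in\mathbb C^{N+1}$ be the lift of $\pi(x)$ whose $0$-th coordinate is $1$.

Each member of $M$, composed with $\pi$, is given by a unique tuple $\sum_j c_je_j$ with $c_j\in\mathbb C^{N+1}$ and $c_0=\hat x$. Let $\mathcal M$ be the closure of the set of points
$$\Big(t,\ \sum_j t^jc_j\zeta^j\Big)\in\mathbb C\times\mathbb C[\zeta]^{N+1},\qquad t\ne0,$$
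obtained in this way. It has dimension $\dim M+1$. Its fiber over $t=0$ contains the constant tuple $\hat x$, and therefore has dimension $\dim M$.

Choose $u$ in this fiber with $\operatorname{td}(u/x)\ge\dim M$. Since $u(0)=\hat x$, the map $\bar u$ lifts to a curve $f_0:\mathbb P^1\to F$ with $f_0(0)=x$, and $f_0$ is free. If $u$ has $s$ distinct base points, then (2) gives
$$\dim M\le d(f_0)+s. \tag{7}$$

**Step 3: the class of $f_0$.** Approach $(0,u)$ along a smooth pointed curve $(B,o)$ whose other points come from $\mathbb C^*\times M$. This defines a rational map $B\times C\dashrightarrow X$. Blow up the point where the section $B\times\{p\}$ meets the fiber over $o$, and repeat with its strict transform, $\operatorname{ord}_o t$ times in all.

The last exceptional curve has multiplicity one in the fiber and has coordinate $\zeta=z/t$. Along its affine part, the map is given by
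$$\sum_j c_je_j(t\zeta)=\sum_j t^jc_j\big(\zeta^j+O(t)\big).$$
This tuple has no common zeros for $t\ne0$, and it restricts to $u(\zeta)$ over $o$. So the exceptional curve is mapped by $\bar u$, and each base point of $u$ is a point of indeterminacy.

Resolving the map and using (1), we find
$$q\alpha=[f_0]+[T'],\qquad T'\text{ effective},\qquad s\le L\cdot T'.$$
Together with (6) and (7), this yields
$$(\mu-1)\,L\cdot T'+\varepsilon(f_0)\le(m+1)g.$$
Thus $\varepsilon(f_0)$ and $[T']$ stay bounded as $q\to\infty$, and $[f_0]/q\to\alpha$. $\square$

*Proof of Proposition 4.1.* The three lemmas give the rationality of $V$ and statement (i).

Suppose $X$ is smooth. A curve $f_0$ produced by Lemma 4.4 is free on $Y$, because $F$ has trivial normal bundle. It passes through a generic point of $F$, where $\pi$ is an isomorphism, so $\pi\circ f_0$ is free on $X$. The divisor $K_Y-\pi^*K_X$ is effective and does not contain the image of $f_0$. So the excess on $X$ is at most the excess on $F$. This proves (ii). $\square$

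## 5. Main Results

### 5.1 The inequality

**Theorem 5.1.** *Let $(X,L)$ be a polarized variety of dimension $n$, with arbitrary singularities and $\mu>0$. Then $b(\mu-1)\le n-\kappa$.*

*Proof.* We may assume $\mu>1$. Apply Theorem 3.3 to the variety $F$ of Proposition 4.1(i). The cycle $T$ has at least $b$ components, so $L\cdot T\ge b$ by (1). Hence
$$n-\kappa=\dim F\ge\operatorname{td}(w/y)\ge\mu b-b. \qquad\square$$

### 5.2 A criterion for $\mathbb Q$-normality

**Theorem 5.2.** *Let $(X,L)$ be a smooth polarized variety of dimension $n$ with $\mu>\frac{n+b}{b+1}$. Then $K_X+\mu L$ is nef. The nef value morphism is a Fano fibration of relative Picard number $b$ over a base of dimension less than $\mu$.*

*Proof.* The hypothesis implies $\mu>1$, and can be written as
$$\mu+b(\mu-1)>n. \tag{8}$$
We claim that every extremal ray $R$ of $\overline{NE}(X)$ with $(K_X+\mu L)\cdot R\le0$ lies in $V$.

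Such a ray is $K_X$-negative. If its contraction is of fiber type, then $R\subset\overline{Mov}(X)$. Since $K_X+\mu L$ is pseudo-effective, $R$ then lies in the spectral face.

Suppose then that the contraction is birational and $R\not\subset V$. Every rational curve $C$ in $R$ has $-K_X\cdot C\ge\mu L\cdot C\ge\mu$. By Proposition 2.2, some fiber has a component $G$ with $\dim G\ge\mu$.

Choose a rational map $\lambda:N_1(X)\to\mathbb R^b$ that is bijective on $V$ and **vanishes on $R$**. Apply Theorem 3.3 with $F=X$, as Proposition 4.1(ii) allows. We get
$$\mu\,L\cdot T\le n+b<\mu(b+1).$$
So $T$ has exactly $b$ components $\ell_1,\dots,\ell_b$, each of $L$-degree less than $2$. By (1) they are unsplit. Their images under $\lambda$ form a basis of $\mathbb R^b$. Hence
$$R\not\subset W:=\operatorname{Span}([\ell_1],\dots,[\ell_b]).$$

Let $\mathcal Z\subset X\times X$ be the smallest closed $k$-subvariety containing $(y,w)$. Its first projection is surjective, and all its fibers have dimension at least $\operatorname{td}(w/y)\ge b(\mu-1)$. The families of the $\ell_i$ are proper. So every pair in $\mathcal Z$ lies on a connected union of rational curves $\ell_1'\cup\dots\cup\ell_b'$ with $\ell'_i\equiv\ell_i$.

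By (8),
$$\dim\big(\mathcal Z\cap(G\times X)\big)\ge\mu+b(\mu-1)>n.$$
So the second projection of this set has a fiber of positive dimension. That is, there are a point $w'\in X$ and a curve $\Gamma\subset G$ with $\Gamma\times\{w'\}\subset\mathcal Z$. Then $\Gamma$ lies in one of the finitely many closed sets
$$\operatorname{Loc}_{\ell_{i_j}}\cdots\operatorname{Loc}_{\ell_{i_1}}(w'),\qquad j\le b.$$
Lemma 2.1 gives $[\Gamma]\in W$. But $[\Gamma]$ generates $R$. This contradiction proves the claim.

The divisor $K_X+\mu L$ vanishes on $V$. By the claim and the Cone Theorem, it is nef. The face of $\overline{NE}(X)$ that it cuts out is generated by extremal rays in $V$, and contains $\mathcal F$. So this face has dimension $b$. Its contraction is the nef value morphism. By Theorem 5.1 and (8), the base has dimension $\kappa\le n-b(\mu-1)<\mu$. $\square$

### 5.3 The case of equality

**Theorem 5.3.** *A smooth polarized variety of dimension $n\ge1$ satisfies $b(\mu-1)=n$ if and only if $X\simeq(\mathbb P^{\mu-1})^b$ and $L\equiv\mathcal O(1,\dots,1)$.*

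*Proof.* The products satisfy the equality. For the converse we use induction on $b$. By Theorems 5.1 and 5.2, $K_X+\mu L\equiv0$. Thus $X$ is Fano and $\rho(X)=b$.

Apply Theorem 3.3 with $F=X$. We get $L\cdot T=b$ and $\operatorname{td}(w/y)=n$. The components of $T$ have $L$-degree $1$ and anticanonical degree $\mu$, and their classes form a basis of $N_1(X)$.

Choose a chain of distinct components $\ell_1,\dots,\ell_j$ from $y$ to $w$. The closed set $\operatorname{Loc}_{\ell_j}\cdots\operatorname{Loc}_{\ell_1}(y)$ is defined over $\overline{k(y)}$ and contains $w$, so it equals $X$. Lemma 2.1 forces $j=b$. The deformations of $\ell_1$ cover $X$, so Theorem 2.3 settles the case $b=1$.

For $b\ge2$, let $D$ be the $\mathbb Q$-divisor class with $D\cdot\ell_1=1$ and $D\cdot\ell_i=0$ for $i>1$. It is nef by Lemma 2.1, and so defines a contraction $\psi:X\to S$. The set $\operatorname{Loc}_{\ell_1}(y)$ has dimension $\mu-1$ [Kol96, IV.2], and $\psi$ maps it finitely onto $S$. So the fiber $G$ through the generic point $w$ is a Fano manifold of dimension $(b-1)(\mu-1)$, with $K_G+\mu L\equiv0$.

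This fiber contains $\ell_2,\dots,\ell_b$, so $\rho(G)\ge b-1$. Theorem 5.1 and induction give $G\simeq(\mathbb P^{\mu-1})^{b-1}$. The lines through $w$ in its factors, together with $\ell_1$, belong to $b$ unsplit covering families of $X$. They have independent classes and anticanonical degree $\mu$. Theorem 2.3 finishes the proof. $\square$

### 5.4 Can the hypotheses be weakened?

**Example 5.4.** Fix integers $r\ge3$ and $b\ge1$. Let $X_1$ be the blowup of $\mathbb P^{2r-1}$ at a point, with hyperplane class $H$ and exceptional divisor $E$. Put
$$X=X_1\times(\mathbb P^{r-1})^{b-1},\qquad L=(2H-E)\boxtimes\mathcal O(1,\dots,1).$$
Then $L$ is ample, and $K_X+rL$ is the pullback of $(r-2)E$. This class spans an extremal ray of the pseudo-effective cone, and it is not nef. So $\mu=r$, the spectral face has dimension $\rho(X)-1=b$, and $L$ is not $\mathbb Q$-normal.

Here $n=r(b+1)-b$, that is, $\mu=\frac{n+b}{b+1}$. Thus Theorem 5.2 is sharp for every $b$, even for toric manifolds.

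**Example 5.5.** Ampleness cannot be replaced by "nef and big". Let $Y$ be a projective small resolution of the Segre cubic threefold $X$, and $L$ the hyperplane class. Then $K_Y=-2L$ and $\rho(Y)=6$, so $(\mu-1)\dim\mathcal F_Y=6>3$. This is why, for singular $X$, the invariant $b$ is measured in $N_1(X)$.

## 6. An Application

Let $P\subset\mathbb R^n$ be a smooth $n$-dimensional lattice polytope, with polarized toric variety $(X,L)$. Its $\mathbb Q$-codegree equals $\mu$ [Mon13, Section 3.2]. The *core* of $P$ is the set of points of $P$ at lattice distance at least $1/\mu$ from every facet. It has dimension $\kappa$. Call a facet a *core facet* if the whole core lies at distance exactly $1/\mu$ from it, and let $c$ be the number of core facets.

The classes in $\overline{Mov}(X)$ are the nonnegative linear relations $\sum a_iv_i=0$ among the primitive facet normals. Let $d_i$ be the lattice distance from the $i$-th facet to a point in the relative interior of the core. On such a relation, $K_X+\mu L$ takes the value $\sum a_i(\mu d_i-1)$. So the spectral face consists of the relations supported on the core facets. Their normals positively span a space of dimension $n-\kappa$ [DRHNP13, Lemma 2.2]. Hence $b=c-n+\kappa$, and Theorem 5.2 gives the following.

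**Corollary 6.1.** *Let $P$ be a smooth $n$-dimensional lattice polytope, and put $b=c-n+\kappa$. If $\operatorname{codeg}_{\mathbb Q}(P)>\frac{n+b}{b+1}$, then $P$ is $\mathbb Q$-normal. The bound is sharp for every $b$.*

In particular, the conjecture stated in [Mon13, Section 1.1] holds, and the two consequences drawn from it there become unconditional. A smooth polytope with $\operatorname{codeg}_{\mathbb Q}(P)>\frac{n+1}2$ is a strict Cayley polytope, and no smooth polytope has $\mathbb Q$-codegree strictly between $\frac{n+1}2$ and $\frac{n+2}2$.
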